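\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\X}{{\mathcal X}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{On the Chern numbers of $p$-adic varieties of given index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary:\ 14G20;\ Secondary:\ 14C17, 14L05, 55N22}
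\keywords{Index; zero-cycles; local fields; Chern numbers; cobordism}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-adic field and $n$ an integer prime to $p$. We determine all
linear congruences between the Chern numbers of smooth projective $K$-varieties
of index divisible by $n$: their cobordism classes span the ideal generated by
$\frac{n}{j}[\PP^{j-1}]$ for $j\mid n$. The same congruences hold for all $n$ if
the variety has a regular projective model, or is a surface. We deduce bounds
for the index of rationally connected varieties, surfaces and hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}
The index $\ind(X)$ of a variety $X$ is the greatest common divisor of the
degrees of its closed points. If $X$ is smooth and projective of dimension $d$,
then $\ind(X)$ divides all Chern numbers of $X$. By Riemann-Roch it divides
$\prod_l l^{\lfloor d/(l-1)\rfloor}\cdot\chi(X,\OO_X)$, see \cite{kollar}, and
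products of generic Severi-Brauer varieties show that this constant is optimal
over a general field. Over local fields more is known. For curves over a
$p$-adic field, Lichtenbaum \cite{licht} found relations between genus, period
and index, and Clark \cite{clark} and Sharif \cite{sharif} showed that there are
no others.

In higher dimension, Esnault, Levine and Wittenberg \cite{elw} treated henselian
discretely valued fields with algebraically closed residue field. They prove
that, away from the residue characteristic, the index divides $\chi(X,\OO_X)$
and even the cobordism class of $X$. Over a $p$-adic field this bounds the
greatest common divisor of the ramification indices of the closed points, and
Wittenberg \cite{witt} obtained a similar bound for their residue degrees. But
these two numbers do not control the index: both are $1$ for a conic without
rational points. To our knowledge, the relations between the index and the Chern
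numbers over a $p$-adic field had not been determined, even for surfaces.

Let $\LL$ be the complex cobordism ring, let $[X]\in\LL$ be the class with the
same Chern numbers as $X$, and consider the ideal
$$J_n=\big(\,\tfrac{n}{j}\,[\PP^{j-1}]\ :\ j\mid n\,\big)\subseteq\LL .$$
The relations are described by this ideal.

\begin{theorem}\label{main}
Let $K$ be a $p$-adic field and $n\geq1$.

1) Let $X$ be a smooth projective $K$-variety of dimension $d$ whose index is
divisible by $n$. Then $[X]\in J_n$ in each of the following cases:
\begin{itemize}
\item[a)] $n$ is prime to $p$;
\item[b)] $X$ has a regular projective model;
\item[c)] $d\leq2$ or $d<2p-2$.
\end{itemize}

2) As an abelian group, $J_n$ is generated by classes of smooth projective
$K$-varieties whose index is divisible by $n$.
\end{theorem}

The generators of $J_n$ are the classes of Severi-Brauer varieties over finite
extensions of $K$. The answer is complete away from $p$, and for surfaces. It is
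not complete at $p$: if $p\mid n$ and $d\geq\max(3,2p-2)$, then we have to assume
a regular model.

\begin{corollary}\label{euler}
1) Let $X$ be a proper $K$-scheme of dimension $d$ and $E$ a coherent sheaf on
$X$. Then the prime to $p$ part of $\ind(X)$ divides
$$\lcm(1,2,\ldots,d+1)\cdot\chi(X,E).$$
So does $\ind(X)$ itself if $d\leq2$, if $d<2p-2$, or if $X$ has a regular
projective model.

2) If $X$ is smooth, projective and rationally connected of dimension $d$, and
$l\neq p$ is a prime, then the $l$-part of $\ind(X)$ is at most $d+1$. Every
prime power $l^a\leq d+1$ is the index of such a variety.
\end{corollary}

In dimension two there is exactly one relation beyond the divisibility of the
Chern numbers. As in Lichtenbaum's theorem, it is a parity condition.

\begin{theorem}\label{surf}
Let $X$ be a smooth projective surface of index $n$ over a $p$-adic field. Then
$$c_1^2(X)/n\equiv c_2(X)/n \pmod 2 .$$
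The index of a K3-surface divides $12$, the index of an Enriques surface divides
$6$, and a geometrically rational surface has index $1$, $2$ or $3$.
\end{theorem}

Theorem \ref{main} contains more information than Corollary \ref{euler}. We
illustrate this with hypersurfaces, whose Euler characteristic is constant in
the Fano range.

\begin{theorem}\label{hyper}
Let $X\subseteq\PP^N_K$ be a smooth hypersurface of degree $m$, let $l\neq p$ be
a prime, and let $l^b$ be the $l$-part of $m$. If $l^a$ divides $\ind(X)$ for
some $a\geq1$, then $N<l^{2b-a+1}$.
\end{theorem}

The case $a=1$ is predicted by a conjecture of Kato and Kuzumaki \cite{kk}; our
interest is in the dependence on $a$. For example, if $p$ is odd, then a smooth
quartic in at least $9$ variables has a zero-cycle of degree $2$.

The proof of Theorem \ref{main} expresses $[X]$ as a sum over the components of
the special fiber. The usual formula of this kind \cite[\S 3.1]{lm} involves the
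formal group law, hence the intersections of different components. After taking
the logarithm it becomes linear in the components, so that conjugate components
contribute equally. This introduces denominators, and $J_n$ is what remains after
clearing them. The use of the Hattori-Stong theorem and of Gabber's alterations
is taken from \cite{elw}. In the last section we apply the same argument to
actions of abelian groups of rank two on complex varieties.

\subsection*{Notation:}
Unless stated otherwise, $K$ is a finite extension of $\Q_p$ with ring of
integers $\OO_K$ and residue field $k$. A variety is an integral scheme of finite
type over a field. It need not be geometrically connected, and degrees, Chern
numbers and Euler characteristics are taken over the base field. A regular
projective model of $X$ is a regular scheme $\X$, flat and projective over the
valuation ring, with generic fiber $X$. For a prime $l$ and an abelian group $A$
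we write $A_{(l)}=A\otimes\Z_{(l)}$.

\section{The cobordism ring}
We first fix our conventions on cobordism; see \cite[\S 4.1, App.~A2]{ravenel}
for the facts quoted here. Let $B=\Z[b_1,b_2,\ldots]$ with $\deg b_i=i$, put
$$\exp(t)=t+b_1t^2+b_2t^3+\cdots,$$
and let $\log(t)$ be the inverse power series. Let $Q$ be the multiplicative
characteristic class with coefficients in $B$ whose value on a line bundle $N$ is
$c_1(N)/\exp(c_1(N))$. For $X$ smooth and projective of dimension $d$ over a
field we define
$$[X]=\int_XQ(T_X)\in B_d .$$
The coefficients of $[X]$ are integral combinations of the Chern numbers of $X$,
and they determine all Chern numbers. The classes of complex varieties span a
subring $\LL\subseteq B$. It is a polynomial ring over $\Z$, it carries the
universal formal group law $\exp(\log s+\log t)$, and by Mi\v s\v cenko's formula
\begin{equation}\label{misc}
\log(t)=\sum_{j\geq1}\frac{[\PP^{j-1}]}{j}\,t^j .
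\end{equation}
The Todd genus is a ring homomorphism $\LL\to\Z$ sending $[X]$ to
$\chi(X,\OO_X)$. We need two results of Levine and Morel
\cite[Thms.~4.3.7, 4.4.7]{lm}.

\begin{theorem}\label{degree}
Let $F$ be a field of characteristic $0$.

1) The classes of smooth projective $F$-varieties span $\LL$.

2) Let $X'\to X$ be a generically finite morphism of degree $\delta$ between
smooth projective $F$-varieties of dimension $d$. Then $[X']-\delta[X]$ lies in
the ideal generated by the classes of the smooth projective $F$-varieties of
dimension less than $d$ which admit a morphism to $X$.
\end{theorem}

Let $\Lambda\subseteq\LL\otimes\Q$ be the $\LL$-module generated by the
coefficients of the logarithm,
$$\Lambda=\sum_{j\geq1}\LL\cdot\frac{[\PP^{j-1}]}{j}.$$

\begin{proposition}\label{ideal}
We have $\LL\cap n\Lambda=J_n$.
\end{proposition}

\begin{proof}
The generators of $J_n$ lie in $\LL\cap n\Lambda$. We check the other inclusion
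after localizing at a prime $l$. Let $l^a$ be the $l$-part of $n$, and put
$\lambda_i=[\PP^{l^i-1}]/l^i$.

By Cartier's theorem \cite[A2.1.18]{ravenel}, the universal formal group law is
strictly isomorphic over $\LL_{(l)}$ to the $l$-typical law with logarithm
$\sum_i\lambda_it^{l^i}$. Thus $\log(t)=\sum_i\lambda_i\theta(t)^{l^i}$ for some
$\theta\in t\LL_{(l)}[[t]]$, so that $\Lambda_{(l)}$ is generated by the
$\lambda_i$. The Hazewinkel generators $v_i\in\LL_{(l)}$ satisfy
\cite[A2.2.1]{ravenel}
\begin{equation}\label{haze}
l\lambda_r=\sum_{i=0}^{r-1}\lambda_i\,v_{r-i}^{\,l^i}\qquad(r\geq1).
\end{equation}

Now let $x\in\LL_{(l)}\cap l^a\Lambda_{(l)}$, and write
$x=l^a\sum_{i=0}^ry_i\lambda_i$ with $y_i\in\LL_{(l)}$ and $r$ minimal. If $r>a$,
then the equation
$$l^{r-a}x=y_r[\PP^{l^r-1}]+\sum_{i<r}l^{r-i}y_i[\PP^{l^i-1}]$$
shows that $l$ divides $y_r[\PP^{l^r-1}]$. The ring $\LL/l$ is a domain, and
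$[\PP^{l^r-1}]$ is not divisible by $l$ because its Todd genus is $1$. Hence $l$
divides $y_r$. By \eqref{haze}, $y_r\lambda_r$ is then a combination of
$\lambda_0,\ldots,\lambda_{r-1}$, contradicting the minimality of $r$. Therefore
$r\leq a$, and $x$ is a combination of the elements
$l^a\lambda_i=l^{a-i}[\PP^{l^i-1}]$ with $i\leq a$, which lie in $(J_n)_{(l)}$.
\end{proof}

\section{The special fiber}
The components of the special fiber may be singular, so we need cobordism
classes for local complete intersections. Let $D$ be a projective local complete
intersection of pure dimension $d$ over a field, with virtual tangent bundle
$T_D\in K_0(D)$. For a line bundle $N$ on $D$ and $j\geq0$ we put
$$\langle D,N\rangle_j=\int_D\exp(c_1(N))^j\,Q(T_D)\in B_{d-j}.$$

\begin{lemma}\label{integral}
We have $\langle D,N\rangle_j\in\LL$. If $m$ divides $\chi(D,E)$ for all vector
bundles $E$ on $D$, then $\langle D,N\rangle_j\in m\LL$.
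\end{lemma}

\begin{proof}
We can assume $j\leq d$. Every $x\in B_{d-j}\otimes\Q$ is obtained by applying a
unique linear form on the polynomials of degree $d-j$ in the Chern classes to the
part of $Q$ of that degree. By the theorem of Hattori \cite{hattori} and Stong
\cite{stong}, $x$ lies in $\LL$ if and only if this form takes integer values on
$\ch(\xi)\td$ for all integral polynomials $\xi$ in the exterior powers of the
universal bundle of rank $d-j$.

Let $T'=T_D-jN$, a virtual bundle of rank $d-j$. Then
$\langle D,N\rangle_j=\int_Dc_1(N)^jQ(T')$, so the corresponding linear form is
$P\mapsto\int_Dc_1(N)^jP(T')$. Since $c_1(N)/\td(N)=\ch(1-N^{-1})$, its value on
$\ch(\xi)\td$ is
$$\int_D\ch\big(\xi(T')(1-N^{-1})^j\big)\td(T_D)
=\chi\big(D,\xi(T')(1-N^{-1})^j\big)$$
by Riemann-Roch for local complete intersections \cite[Cor.~18.3.1]{fulton}.
This is a multiple of $m$, hence $\frac1m\langle D,N\rangle_j\in\LL$. The first
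statement is the case $m=1$.
\end{proof}

For the rest of this section, $R$ is a henselian discrete valuation ring with
arbitrary residue field $k$, and $X$ is a smooth projective variety of dimension
$d$ over its fraction field, with regular projective model $\X$. We write the
special fiber as $\sum_De_DD$, where $D$ runs through the reduced irreducible
components, and we let $N_D=\OO_\X(D)|_D$. Each $D$ is a Cartier divisor on a
regular scheme, hence a local complete intersection over $k$.

\begin{proposition}\label{formula}
1) We have $[X]=\sum_De_D\,\lambda(D)$, where
$$\lambda(D)=\sum_{j=1}^{d+1}\frac{[\PP^{j-1}]}{j}\,
\langle D,N_D\rangle_{j-1}\in\Lambda .$$

2) For $E\in K_0(\X)$ we have
$$\chi(X,E)=\sum_De_D\sum_{j=1}^{d+1}\frac1j\,
\chi\big(D,E\cdot(1-N_D^{-1})^{j-1}\big).$$
\end{proposition}

\begin{proof}
1) Embed $\X$ into a projective space $P$ over $R$. The embedding is regular, and
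$T=T_{P/R}-N_{\X/P}\in K_0(\X)$ restricts to $T_X$ on the generic fiber.
Computing the normal bundle of $D$ in $P$ through $\X$ and through $P_k$ gives
$N_{\X/P}+N_D=N_{D/P_k}+1$ in $K_0(D)$, hence
\begin{equation}\label{tangent}
T|_D=T_D+N_D-1.
\end{equation}
Specialization of cycles commutes with Chern classes and preserves degrees
\cite[\S 20.3]{fulton}, so that
$$[X]=\sum_De_D\int_DQ(T)=\sum_De_D\int_DQ(N_D)\,Q(T_D).$$
With $u=\exp(c_1(N_D))$, formula \eqref{misc} gives
$$Q(N_D)=\frac{\log(u)}{u}=\sum_{j\geq1}\frac{[\PP^{j-1}]}{j}\,u^{j-1},$$
and the terms with $j>d+1$ vanish on $D$. This proves the formula, and
$\lambda(D)\in\Lambda$ by Lemma \ref{integral}.

2) In the same way, Riemann-Roch on $X$ and \eqref{tangent} give
$$\chi(X,E)=\sum_De_D\int_D\ch(E)\td(N_D)\td(T_D).$$
We substitute $t/(1-e^{-t})=\sum_{j\geq1}(1-e^{-t})^{j-1}/j$ with $t=c_1(N_D)$,
and apply Riemann-Roch on $D$.
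\end{proof}

The link with the index is the following standard lemma; compare \cite{ctsaito}.

\begin{lemma}\label{points}
1) Let $y$ be a regular closed point of $D$ which lies on no other component.
Then $X$ has a closed point of degree $e_D[k(y):k]$.

2) If $k$ is finite and $D$ has $f_D$ geometric components, then $\ind(X)$
divides $e_Df_D$.
\end{lemma}

\begin{proof}
1) Choose regular parameters $t_0,\ldots,t_d$ of $\OO_{\X,y}$ such that $t_0$
defines $D$. Then $A=\OO_{\X,y}/(t_1,\ldots,t_d)$ is a discrete valuation ring in
which a uniformizer of $R$ has valuation $e_D$, and its generic point is a closed
point $x$ of $X$. The closure of $x$ in $\X$ is integral and finite over $R$. It
is local because $R$ is henselian, hence equal to $\Spec A$. Thus the degree of
$x$ is the rank $e_D[k(y):k]$ of $A$ over $R$.

2) The regular points of $D$ lying on no other component form a geometrically
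integral variety over the extension of $k$ of degree $f_D$. By the Lang-Weil
estimate it has a point over every sufficiently large finite extension of this
field. We apply 1) for two extensions of coprime degrees.
\end{proof}

\section{The index}
We return to a $p$-adic field $K$.

\begin{proposition}\label{regular}
Let $X$ be a smooth projective $K$-variety of dimension $d$ with a regular
projective model, and let $n$ divide $\ind(X)$. Then $[X]\in J_n$, and $n$
divides $\lcm(1,\ldots,d+1)\,\chi(X,E)$ for every coherent sheaf $E$ on $X$.
\end{proposition}

\begin{proof}
Let $\X$ be the model, and let $R$ be a finite unramified extension of $\OO_K$
over whose residue field all components of the special fiber are geometrically
irreducible. The scheme $\X_R$ is regular, and base change does not affect $[X]$
or $\chi(X,E)$. A component $D$ of the special fiber of $\X$ splits into $f_D$
components of multiplicity $e_D$. These are permuted transitively by the Galois
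group, so $\lambda$ takes the same value on all of them. Let $D'$ be one of them.
Applying Proposition \ref{formula}(1) to the connected components of $\X_R$, we
obtain
$$[X]=\sum_De_Df_D\,\lambda(D').$$
By Lemma \ref{points}(2) this lies in $n\Lambda$, hence in $J_n$ by Proposition
\ref{ideal}.

The sheaf $E$ extends to a coherent sheaf on $\X$, which has a finite resolution
by vector bundles. In Proposition \ref{formula}(2) for $\X_R$, conjugate
components again contribute equally, and each inner sum becomes an integer after
multiplication by $\lcm(1,\ldots,d+1)$.
\end{proof}

To dispense with the model, we use the following known results.

\begin{proposition}\label{alter}
Let $X$ be a smooth projective $K$-variety and $l$ a prime. If $l\neq p$ or
$\dim X\leq2$, then there is a generically finite morphism $X'\to X$ of degree
prime to $l$ from a smooth projective $K$-variety with a regular projective
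model.
\end{proposition}

\begin{proof}
For $l\neq p$ this is Gabber's refinement of de Jong's theorem
\cite[Thm.~2.4]{gabber}, applied to any flat projective model of $X$. If
$\dim X\leq2$, then $X$ has a regular proper model by Cossart and Piltant
\cite{cp}. By Chow's lemma, the blow-up of some ideal on this model is projective
over $\OO_K$. The ideal becomes invertible after a sequence of blow-ups in
regular centers \cite[\S 4]{cp}. The resulting scheme is regular and projective,
and its generic fiber maps birationally to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
1) Case b) is Proposition \ref{regular}. In the other cases we show that
$[X]\in(J_n)_{(l)}$ for every prime $l$. If $l\nmid n$ there is nothing to prove,
because $n\in J_n$.

Assume that $l\neq p$ or $d\leq2$, and argue by induction on $d$. Let $X'\to X$
be as in Proposition \ref{alter}, of degree $\delta$. Every variety with a
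morphism to $X$ has index divisible by $n$. Hence $[X']\in J_n$ by Proposition
\ref{regular}, and $[X']-\delta[X]\in(J_n)_{(l)}$ by Theorem \ref{degree}(2) and
the induction hypothesis. As $\delta$ is prime to $l$, we get
$[X]\in(J_n)_{(l)}$.

It remains to consider $l=p$ and $d<2p-2$. The coefficients of $[X]$ are degrees
of zero-cycles, so $[X]\in nB$. The ring $B$ is generated by the coefficients
$m_i=[\PP^i]/(i+1)$ of the logarithm. For $i\leq d$ and $i\neq p-1$ we have
$m_i\in\LL_{(p)}$, and $m_{p-1}$ occurs at most once in a monomial of degree $d$.
Thus $B_d\subseteq\Lambda_{(p)}$, and we conclude with Proposition \ref{ideal}.

2) For $j\mid n$, let $F/K$ be an extension of degree $n/j$. By local class field
theory there is a central division algebra of degree $j$ over $F$. Its
Severi-Brauer variety, viewed as a $K$-variety, has index $n$ and class
$\frac nj[\PP^{j-1}]$. The components of its product with any smooth projective
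$K$-variety have index divisible by $n$, and their classes lie in $J_n$. By
Theorem \ref{degree}(1) these classes span $J_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{euler}]
1) The case of a regular model is contained in Proposition \ref{regular}.
Otherwise let $n=\ind(X)$ if $d\leq2$ or $d<2p-2$, and let $n$ be the prime to
$p$ part of $\ind(X)$ if not. By Chow's lemma, resolution of singularities and
induction on the dimension of the support, the Grothendieck group of coherent
sheaves on $X$ is generated by the classes $Rf_*\OO_W$, for $f:W\to X$ a morphism
from a smooth projective variety of dimension at most $d$. By Theorem \ref{main},
$[W]$ is an $\LL$-linear combination of the $\frac nj[\PP^{j-1}]$ with $j\mid n$
and $j\leq d+1$. Taking the Todd genus, we see that $n$ divides
$\lcm(1,\ldots,d+1)\,\chi(W,\OO_W)$.

2) The bound follows from 1) because $\chi(X,\OO_X)=1$. The index $l^a$ is
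attained by the product of a projective space with the Severi-Brauer variety of a
division algebra of degree $l^a$.
\end{proof}

\section{Surfaces and hypersurfaces, examples}
\subsection*{Surfaces}
The group $\LL_2$ has the basis $[\PP^2]$, $[\PP^1]^2$, and the class
$x=\alpha[\PP^2]+\beta[\PP^1]^2$ has
$$c_1^2=9\alpha+8\beta,\qquad c_2=3\alpha+4\beta,\qquad\chi=\alpha+\beta .$$
It lies in $J_n$ if and only if $n$ divides $3\alpha=c_1^2-2c_2$ and
$2\beta=2c_2-6\chi$. Since $12\chi=c_1^2+c_2$, we obtain
\begin{equation}\label{degtwo}
x\in J_n\quad\Longleftrightarrow\quad
n\mid c_1^2,\quad n\mid c_2,\quad 2n\mid c_1^2+c_2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{surf}]
The congruence follows from Theorem \ref{main} and \eqref{degtwo}. It says that
$n$ divides $6\chi(X,\OO_X)$, which is $12$ for K3-surfaces, and $6$ for Enriques
surfaces and geometrically rational surfaces.

We have to exclude $n=6$ for a geometrically rational surface. The index is a
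birational invariant, so by \cite{isk} we can assume that $X$ is a conic bundle
over a conic or a del Pezzo surface. In the first case $n$ divides $4$. In the
second case $n$ divides the degree $c_1^2\leq9$, so only degree $6$ has to be
considered. Then the complement of the six lines is a torsor under a torus $S$ of
dimension two, and Galois acts on the character lattice $\hat S$ through a group
$G$ of symmetries of the hexagon.

If $3\nmid|G|$, then the torsor becomes trivial over the splitting field of $S$,
whose degree is a power of $2$. Otherwise, the rotation of order $3$ generates a
normal subgroup of $G$ without invariants in $\hat S$, so that $H^1(G,\hat S)$ is
killed by $3$. By local duality the same holds for $H^1(K,S)$. The torsor is then
induced from a torsor under the $3$-torsion of $S$, and $n$ divides $9$.
\end{proof}

\begin{example}
Let $X\subseteq\PP^{2r}_K$ be a complete intersection of $r$ quadrics, not
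necessarily smooth. It has dimension $r$ and degree $2^r$, and the Koszul complex
shows that $\chi(X,\OO_X)=1$. If $p$ is odd or $r\leq2$, then by Corollary
\ref{euler} the index of $X$ is a power of $2$ which is at most $r+1$.
\end{example}

For $r=2$ and $X$ smooth, Creutz and Viray \cite{cv} proved the stronger
statement that $X$ has a point of degree at most $2$.

\subsection*{Hypersurfaces}
Let $\exp(m\log t)=\sum_{i\geq1}\gamma_it^i\in\LL[[t]]$ be multiplication by $m$
in the universal formal group law.

\begin{proposition}\label{series}
If the index of a smooth hypersurface of degree $m$ in $\PP^N_K$ is divisible by
an integer $n$ prime to $p$, then $\gamma_1,\ldots,\gamma_N\in J_n$.
\end{proposition}

\begin{proof}
For $1\leq j\leq N$, a general linear section is a smooth hypersurface
$H_j\subseteq\PP^j_K$ whose components have index divisible by $n$. Thus
$[H_j]\in J_n$. If $h$ is the hyperplane class, then
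$\exp(mh)=\sum_i\gamma_i\exp(h)^i$, so that
$$[H_j]=\int_{\PP^j}\exp(mh)\,Q(T_{\PP^j})=\sum_{i=1}^j\gamma_i\,[\PP^{j-i}].$$
The statement follows by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyper}]
Let $A=\Z_l[\sqrt l\,]$, with valuation $v$ normalized by $v(l)=1$. Let
$\varphi:\LL\to A$ classify the $l$-typical formal group law with Hazewinkel
parameters $v_1=\sqrt l$, $v_2=1$, and $v_i=0$ for $i>2$. By \eqref{haze} we have
$l\varphi(\lambda_1)=\sqrt l$ and
$$l\varphi(\lambda_i)=\varphi(\lambda_{i-1})\,(\sqrt l\,)^{l^{i-1}}
+\varphi(\lambda_{i-2})\qquad(i\geq2).$$
By induction, $v(\varphi(\lambda_i))=-i/2$, because the second summand has the
smaller valuation. The ideal $J_{l^a}$ is generated by the $l^a\lambda_i$ with
$i\leq a$, so $v\circ\varphi\geq a/2$ on $J_{l^a}$.

Since $\ind(X)$ divides $m$, we have $a\leq b$. Put $i=2b-a+1$. By the lemma
below, $\varphi(\gamma_{l^i})$ has valuation $(a-1)/2$. Hence
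$\gamma_{l^i}\notin J_{l^a}$, and Proposition \ref{series} gives $N<l^i$.
\end{proof}

\begin{lemma}
We have $v(\varphi(\gamma_{l^i}))=b-i/2$ for $1\leq i\leq2b$.
\end{lemma}

\begin{proof}
For a non-zero series $f=\sum_{j\geq1}f_jt^j$ over $A$ and $\rho>0$, let
$w_f(\rho)=\min_j(v(f_j)+j\rho)$. This function is continuous, increasing and
piecewise linear, and $v(f(x))=w_f(v(x))$ for $x\in\bar\Q_l$ whenever $v(x)>0$ is
not a break point. Hence $w_{f\circ g}=w_f\circ w_g$.

Multiplication by an integer prime to $l$ has $w(\rho)=\rho$. Multiplication by
$l$ has linear term $lt$, is congruent to $v_1t^l$ modulo $(l,t^{l+1})$, and is
congruent to $v_2t^{l^2}$ modulo $(l,v_1,t^{l^2+1})$. With
$\rho_0=\frac1{2(l-1)}$, its function is therefore
$$w(\rho)=\begin{cases}
l^2\rho,&\rho\leq\rho_0/l;\\
\frac12+l\rho,&\rho_0/l\leq\rho\leq\rho_0;\\
1+\rho,&\rho_0\leq\rho,
\end{cases}$$
and the function of multiplication by $m$ is the $b$-th iterate of $w$.

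Let $l^{-i}\rho_0<\rho<l^{1-i}\rho_0$. The first $\lfloor i/2\rfloor$ iterations
are given by the first formula. If $i$ is odd, then the next one is given by the
second formula. All remaining ones are given by the third. Thus the $b$-th
iterate equals $b-i/2+l^i\rho$ on this interval, which gives the valuation of the
coefficient of $t^{l^i}$.
\end{proof}

\section{Actions of abelian groups}
We end with the analog of Theorem \ref{main} in which inertia and Frobenius are
replaced by two commuting automorphisms. For $n=l$ prime and $G$ an $l$-group, it
is contained in the theorem of Conner-Floyd \cite{cf} and tom Dieck \cite{td} on
actions without fixed points.

\begin{theorem}\label{action}
Let $G$ be a finite abelian group generated by two elements, acting on a smooth
projective complex scheme $Y$. If $n$ divides the cardinality of every orbit,
then $[Y]\in J_n$. For $G=(\Z/n)^2$, these classes span $J_n$.
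\end{theorem}

\begin{proof}
In this proof we let $k=\C((s))$ and $K=k((t))$. Choose a surjection $\psi$ from
$\Gal(\bar K/K)\cong\hat\Z^2$ to $G$, and let $X$ be the twist of $Y_K$ by
$\psi$, so that $[X]=[Y]$.

A point of $X$ over a finite extension $F$ is a point $y\in Y(\bar K)$ with
$\sigma(y)=\psi(\sigma)y$ for all $\sigma\in\Gal(\bar K/F)$. The rank two
valuation of $K$ is henselian with residue field $\C$, so it defines a
specialization map $Y(\bar K)\to Y(\C)$ which is Galois invariant and
$G$-equivariant. The specialization of $y$ is thus fixed by
$\psi(\Gal(\bar K/F))$, a subgroup whose index divides $[F:K]$. Hence $n$ divides
$[F:K]$, and every component of $X$ has index divisible by $n$. We can treat the
components separately.

By resolution of singularities, $X$ has a regular projective model over $k[[t]]$
such that all components $D$ of the special fiber are smooth. The index of a
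smooth variety does not change when passing to a dense open subset, so Lemma
\ref{points}(1) shows that $n$ divides $e_D\ind(D)$. Over $\C((s))$, the index of
$D$ divides $\chi(D,E)$ for every coherent sheaf $E$ by \cite{elw}. Lemma
\ref{integral} now gives $\lambda(D)\in\ind(D)\Lambda$. Thus $[X]\in n\Lambda$ by
Proposition \ref{formula}, and $[X]\in J_n$ by Proposition \ref{ideal}.

For the converse, let $j\mid n$ and let $H\cong\Z/n\times\Z/j$ be a subgroup of
index $n/j$ in $(\Z/n)^2$. It acts on $\PP^{j-1}$ through the Heisenberg action of
$(\Z/j)^2$. The stabilizers in $(\Z/j)^2$ are isotropic for the commutator
pairing, so all orbits have cardinality divisible by $j$. Hence all orbits of $G$
on $G\times_H\PP^{j-1}$ have cardinality divisible by $n$, and this scheme has
class $\frac nj[\PP^{j-1}]$. Its products with varieties with trivial action span
$J_n$.
\end{proof}

\begin{corollary}
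An abelian $l$-group of rank at most two, acting on a smooth projective
rationally connected complex variety of dimension $d$, has an orbit with at most
$d+1$ points.
\end{corollary}

\begin{proof}
The cardinality $l^a$ of a smallest orbit divides that of every orbit. Applying
the Todd genus to Theorem \ref{action}, we see that $l^a$ divides
$\lcm(1,\ldots,d+1)$.
\end{proof}

\end{document}
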